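\documentclass[10pt]{amsart}
\usepackage{amssymb,hyperref}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}\newcommand{\A}{\mathbb A}\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}\newcommand{\DD}{\mathbb D}\newcommand{\bG}{\mathbf G}
\newcommand{\cO}{\mathcal O}\newcommand{\Ob}{\overline{\mathcal O}}
\newcommand{\cM}{\mathcal M}\newcommand{\cU}{\mathcal U}\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}\newcommand{\cS}{\mathcal S}\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}\newcommand{\cQ}{\mathcal Q}\newcommand{\cP}{\mathcal P}
\newcommand{\m}{\mathfrak m}\newcommand{\n}{\mathfrak n}\newcommand{\e}{\mathbf e}
\newcommand{\rbar}{\overline r}\newcommand{\rhobar}{\overline\rho}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Tr}{Tr}
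\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\val}{val}\DeclareMathOperator{\Sh}{Sh}
\numberwithin{equation}{subsection}
\newtheorem{ithm}{Theorem}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lm}[equation]{Lemma}
\theoremstyle{definition}\newtheorem{df}[equation]{Definition}
\theoremstyle{remark}\newtheorem{rk}[equation]{Remark}
\renewcommand{\theenumi}{\roman{enumi}}

\begin{document}

\title[Mod $p$ local-global compatibility for $\GL_n$]{On mod $p$ local-global compatibility for $\GL_n$ without genericity assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F/F^+$ be a CM extension with $F^+\ne\Q$, and let $w|p$ be a place of $F$ that is split over $F^+$. Let $\rbar$ be an absolutely irreducible $n$-dimensional mod $p$ representation of $\Gal_F$ that is automorphic on a definite unitary group. We prove that the action of $\GL_n(F_w)$ on the Hecke eigenspace of $\rbar$ determines $\rbar|_{\Gal_{F_w}}$. The prime $p$, the field $F_w$, the local representation and the level are arbitrary, and there is no Taylor--Wiles or flatness hypothesis. Along the way we show that Scholze's functor is left exact modulo a class of degenerate representations, and we prove a weak Lefschetz theorem for its coefficient sheaves.
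\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation and statement of main results}\label{sec:intro}

Let $K/\Q_p$ be a finite extension and let $n\ge2$. A mod $p$ Langlands correspondence should attach distinct smooth representations of $\GL_n(K)$ to distinct $n$-dimensional representations of $\Gal_K$. Beyond $\GL_2(\Q_p)$ the available candidates are Hecke eigenspaces of mod $p$ automorphic forms on definite unitary groups. These spaces have no Galois action, and it is not clear that they remember the local Galois representation. We prove that they do whenever the global Galois representation is absolutely irreducible.

We first describe the setting. Let $F/F^+$ be a CM extension with $F^+\neq\Q$. Let $\bG_{/F^+}$ be an outer form of $\GL_n$ that splits over $F$ and is compact at infinity. Let $v|p$ be a place of $F^+$ that splits in $F$, choose $w|v$, and put $K=F_w$, so that $\bG(F_v^+)\cong\GL_n(K)$. Let $\F/\F_p$ be finite. Take any compact open subgroup $U^v\le\bG(\A_{F^+}^{\infty,v})$ and any finite-dimensional smooth $\F$-representation $V$ of $U^v$, and set
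\[
S(U^v,V)=\{f:\bG(F^+)\backslash\bG(\A^\infty_{F^+})\to V\text{ continuous}: f(gu)=u^{-1}f(g)\ \ \forall u\in U^v\}.
\]
This is an admissible representation of $\GL_n(K)$. It has a commuting action of the Hecke algebra $\T$ at almost all split places. An absolutely irreducible $\rbar:\Gal_F\to\GL_n(\F)$ defines a maximal ideal $\m_{\rbar}\subset\T$, see \S\ref{sec:inputs}. We put
\[
\pi(\rbar)=S(U^v,V)[\m_{\rbar}],\qquad \rhobar=\rbar|_{\Gal_K},
\]
and we assume that $\pi(\rbar)\ne0$. We call all of this a \emph{global datum} for $(n,K,\F)$.

\begin{ithm}[Thm.\ \ref{thm:main}]\label{ithm:main}
The $\GL_n(K)$-representation $\pi(\rbar)$ determines $\rhobar$. More precisely, let $(\pi,\rhobar)$ and $(\pi',\rhobar')$ come from any two global data for $(n,K,\F)$.
\begin{enumerate}
\item If $\pi^{\oplus a}\cong\pi'^{\oplus b}$ for some $a,b\ge1$, then $\rhobar\cong\rhobar'$.
\item If $\pi$ embeds in a finite direct sum of copies of $\pi'$, then $\rhobar$ embeds in a finite direct sum of copies of $\rhobar'$.
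\end{enumerate}
\end{ithm}

For absolutely irreducible $\rbar$, this proves \cite[Conj.\ 1.0.1]{PQ} and answers Question (B) of \cite{LLMPQ}.

Following work of Breuil--Diamond \cite{BD} on $\GL_2$, Herzig--Le--Morra \cite{HLM} recovered $\rhobar$ from $\pi(\rbar)$ when $n=3$, $K=\Q_p$, and $\rhobar$ is upper-triangular, maximally non-split and generic, under a freeness hypothesis. Park--Qian \cite{PQ} treated generic ordinary $\rhobar$ for $\GL_n(\Q_p)$. The most general result obtained by this method is due to Le--Le Hung--Morra--Park--Qian \cite{LLMPQ}. It requires $K$ to be unramified, $\rbar(\Gal_{F(\zeta_p)})$ to be adequate, and $\pi(\rbar)$ to contain a $5n$-generic Fontaine--Laffaille Serre weight.

A second method is due to Scholze \cite{Sch18}, who used the Lubin--Tate tower to settle the analogous question for $n=2$ and definite quaternion algebras. For $n>2$ it was pursued by Liu \cite{Liu} and Liu--Qian \cite{LQ}. They recover $\rhobar$ when it is multiplicity free, assuming that the dual of completed cohomology is flat over the Hecke algebra. These three papers are the closest to ours.

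Our recipe for $\rhobar$ also starts from Scholze's functors $\cS^i$. They take admissible representations of $\GL_n(K)$ to admissible representations of $D^\times$ with a commuting $\Gal_K$-action, where $D$ is the division algebra over $K$ of invariant $1/n$. In \S\ref{sec:deg} we define a Serre subcategory of \emph{degenerate} admissible representations of an open subgroup of $D^\times$. Let $\cQ$ be the quotient category.

\begin{ithm}[Thms.\ \ref{thm:low} and \ref{thm:nondeg}]\label{ithm:local}
Let $\Pi$ be an admissible mod $p$ representation of $\GL_n(K)$.
\begin{enumerate}
\item $\cS^i(\Pi)$ is degenerate for $i<n-1$. Hence $\cS^{n-1}$ is left exact as a functor to $\cQ$.
\item Suppose that $\Pi$ is non-zero and injective over some compact open subgroup. Let $\m$ be an ideal of a commutative ring of endomorphisms of $\Pi$, such that every vector is killed by a power of $\m$. Then $\cS^{n-1}(\Pi[\m])$ is not degenerate.
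\end{enumerate}
\end{ithm}

\begin{ithm}[Thm.\ \ref{thm:typic}]\label{ithm:typic}
For every global datum there is a non-zero object $\tau$ of $\cQ$ and a $\Gal_K$-equivariant isomorphism $\cS^{n-1}(\pi(\rbar))\cong\rhobar\otimes_\F\tau$ in $\cQ$.
\end{ithm}

Theorem \ref{ithm:main} follows by cancelling $\tau$. Unlike \cite{HLM}, we do not obtain closed formulas for invariants of $\rhobar$. We also do not address the converse question, whether $\rhobar$ determines $\pi(\rbar)$ up to multiplicity.

\subsection{Methods used}

The difficulty for $n>2$ is that $\cS^{n-1}$ need not commute with passing to a Hecke eigenspace. The error terms come from the functors $\cS^i$ with $i<n-1$. We separate them from the main term by a mod $p$ wave front set.

A deep congruence subgroup of $D^\times$ is nearly abelian, so a character $\xi$ of the additive group $D$ defines a character of it modulo $p$. The logarithm of $\xi$ gives an $n\times n$ matrix. We show that, after twisting by $\xi$, the cohomology of $\PP^{n-1}$ is concentrated near the hyperplanes stable under that matrix (Proposition \ref{prop:twist}). This is a mod $p$ counterpart of the differential equations of geometric Sen theory \cite{Pan,RC}, although our proof does not use that theory. If the matrix is regular, some hypersurface avoids these finitely many points. A weak Lefschetz theorem then gives Theorem \ref{ithm:local}(i). We prove it in the appendix by a tropical version of the bumping method of Andreotti--Grauert \cite{AG}.

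For Theorem \ref{ithm:local}(ii) we construct eigenvectors for a regular nilpotent $\xi$ by hand. They come from vectors of $\Pi$ whose level drops after conjugation by a torus element, a device that goes back to Rodier's work on Whittaker models \cite{Rod}. They are therefore killed by an unusually small power of $\m$. Proposition \ref{prop:frob} shows that this is enough.

For Theorem \ref{ithm:typic} we use $p$-adic uniformization, as in \cite{Sch18,Liu}. Theorem \ref{ithm:local}(i) replaces the usual assumption that the cohomology of the Shimura variety lies in the middle degree. We also need a variant of the criteria of Boston--Lenstra--Ribet \cite{BLR} and Fayad--Nekov\'a\v r \cite{FN}, and Emerton's idea of using the density of algebraic vectors.

\subsection{Notation}

Put $d=n-1$, $N=n^2[K:\Q_p]$ and $G=\GL_n(K)$. For $k\ge2$ let $G_k=1+p^kM_n(\cO_K)$ and $H_k=1+p^k\cO_D$. These are uniform pro-$p$ groups of dimension $N$. We write $H=H_2$, and $\Tr$ for the (reduced) trace followed by $\Tr_{K/\Q_p}$. Pontryagin duals are denoted by $(\cdot)^\vee$, and $\cO_\F=W(\F)$.

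Let $C$ be the completed algebraic closure of $K$, with $\val(p)=1$, and let $\Ob=\cO_C/p$. The letter $C'$ denotes a complete algebraically closed extension of $C$. The letter $\epsilon$ denotes a rational number in $(0,1)$, and $p^\epsilon$ an element of valuation $\epsilon$. ``Almost'' refers to the maximal ideal of $\cO_C$. We freely use tilting, almost purity, and the almost acyclicity of $\cO^+/p$ on affinoid perfectoid spaces \cite{Sch12,Sch13}.

\section{The local automorphic side}

In this section we define degenerate representations and establish their formal properties. Representations of $H$ are smooth and over $\F_p$. A representation over $\F$ is viewed as one over $\F_p$.

\subsection{Uniform bounds}

Let $H'$ be a uniform group of dimension $N$, and let $\n$ be the augmentation ideal of $\F_p[[H']]$. The graded ring of $\n$ is a polynomial ring in $N$ variables \cite[Thm.\ 7.24]{DDMS}, and every representation $\sigma$ of $H'$ satisfies
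\begin{equation}\label{eq:levels}
\sigma[\n^{p^i}]\subseteq\sigma^{H'^{p^i}}\subseteq\sigma[\n^{Np^i}].
\end{equation}

\begin{lm}\label{lm:AR}
Let $\sigma\twoheadrightarrow\sigma''$ be a surjection of admissible representations of $H$, and let $\cC$ be a bounded complex of representations with admissible cohomology. There is an integer $c$ such that for all $k\ge2$:
\begin{enumerate}
\item $(\sigma'')^{H_k}$ lies in the image of $\sigma^{H_{k+c}}$;
\item the restriction $H^j(H_k,\sigma)\to H^j(H_{k+c},\sigma)$ is zero for $j>0$;
\item the inflation $H^j(H_k/H_{k+c},\sigma^{H_{k+c}})\to H^j(H_k,\sigma)$ is surjective;
\item $H^i(\cC)^{H_k}$ lies in the image of $H^i(H_{k+c},\cC)$.
\end{enumerate}
\end{lm}

\begin{proof}
The $\n$-adic filtration of $\F_p[[H]]$ is complete with noetherian graded ring, so it has the Artin--Rees property \cite[Ch.\ II]{LvO}. Apply this to $(\sigma'')^\vee\subseteq\sigma^\vee$. We get $b$ such that $\sigma''[\n^i]$ lies in the image of $\sigma[\n^{i+b}]$ for all $i$. Now (i) follows from \eqref{eq:levels}. For (ii), apply (i) to the differentials of a finite resolution of $\sigma$ by admissible injectives.

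By (ii), replacing the normal subgroup $H_{k'}$ by $H_{k'+c}$ moves a class of $H^j(H_k,\sigma)$ one step deeper in the Hochschild--Serre filtration, unless it is already inflated. This gives (iii) with $Nc$ in place of $c$. The obstruction in (iv) lies in $H^{i+1}(H_k,\tau_{<i}\cC)$. By (ii) it dies after a bounded number of restrictions.
\end{proof}

\subsection{Group algebra operators}\label{sec:deg}

A \emph{character of $D$} over $C'$ is a continuous homomorphism $\xi:(D,+)\to1+\m_{C'}$. There is a unique element of $D\otimes_{\Q_p}C'$ whose trace pairing with $X\in D$ is $\log\xi(X)$. Let $A_\xi$ be its image in $D\otimes_KC'\cong M_n(C')$. We call $\xi$ \emph{regular} if only finitely many hyperplanes are stable under $A_\xi$.

Fix integers $R,a\ge0$. For $k\gg0$ the maps $X\mapsto\exp(p^kX)$ and $X\mapsto1+p^kX$ induce the same group isomorphism
\begin{equation}\label{eq:ab}
p^{-R}\cO_D/p^a\cO_D\xrightarrow{\ \sim\ }H_{k-R}/H_{k+a}.
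\end{equation}
Taking $a$ so large that $\xi\equiv1\bmod p$ on $p^a\cO_D$, we get a character
\[
\xi_k:H_{k-R}\to(\cO_{C'}/p)^\times .
\]
For an element $\Delta=\sum c_X[X]$ of the group algebra $\Ob[D]$ of the additive group, put
\[
\Delta_k=\sum c_X\exp(p^kX)\in\Ob[H]\quad(k\gg0),\qquad\xi(\Delta)=\sum c_X\xi(X)\in\cO_{C'}/p.
\]
By \eqref{eq:ab}, $(\Delta\Delta')_k$ and $\Delta_k\Delta'_k$ have the same image in $\Ob[H/H_{k+a}]$ for $k\gg0$.

\begin{df}
Let $\xi$ be a character of $D$ over $C$. An admissible representation $\sigma$ of $H$ is \emph{$\xi$-null} if for all $a$ and $\epsilon$ there is $\Delta\in\Ob[D]$ such that $\val\xi(\Delta)<\epsilon$ and $\Delta_k$ kills $\sigma^{H_{k+a}}\otimes\Ob$ for $k\gg0$. It is \emph{degenerate} if it is $\xi$-null for every regular $\xi$. A finitely generated $\cO_\F[[H]]$-module $M$ is degenerate if $(M/p)^\vee$ is.
\end{df}

\begin{lm}\label{lm:formal}
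Let $\cC$ be a bounded complex with admissible cohomology.
\begin{enumerate}
\item The $\xi$-null representations form a Serre subcategory. So do the degenerate representations and the degenerate modules.
\item All $H^i(\cC)$ are $\xi$-null if and only if for all $a,\epsilon$ there is $\Delta$ such that $\val\xi(\Delta)<\epsilon$ and $\Delta_k$ kills $H^*(H_{k+a},\cC)\otimes\Ob$ for $k\gg0$.
\item In that case, given $i$ and $\epsilon$, for all large $R$ and then all $k\gg0$, the group $H^i(H_{k-R},\cC\otimes\xi_k^{-1})$ is killed by $p^\epsilon$.
\item If $M$ is a degenerate module, then so is each $\Ext^i_{\cO_\F[[H]]}(M,\cO_\F[[H]])$.
\end{enumerate}
\end{lm}

\begin{proof}
(i) Subrepresentations are clear. For extensions multiply the two operators, and for quotients use Lemma \ref{lm:AR}(i). If $M'\subseteq M$ are modules, then $M'/p$ is a subquotient of some $M/p^l$.

(ii) The ``if'' part follows from Lemma \ref{lm:AR}(iv). For the converse we may assume, by taking products of operators, that $\cC$ is a single representation $\sigma$. The group $H_{k-R}/H_{k+a+c}$ is abelian, so it acts on $H^j(H_{k+a}/H_{k+a+c},\sigma^{H_{k+a+c}})$ through the coefficients only. Now use Lemma \ref{lm:AR}(iii).

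(iii) Take $a$ large and $\Delta$ as in (ii), supported in $p^{-R}\cO_D$. As $H_{k-R}/H_{k+a}$ is abelian, the endomorphism $\Delta_k\otimes1$ of the coefficients acts on
\[
H^l\bigl(H_{k-R}/H_{k+a},H^j(H_{k+a},\cC)\otimes\xi_k^{-1}\bigr)
\]
as the scalar $\xi(\Delta)$. So this scalar kills the Hochschild--Serre terms. Their number is bounded in terms of $i$ and $\cC$, and $\val\xi(\Delta)$ can be made arbitrarily small.

(iv) Let $P=M\otimes^L_{\cO_\F}\F$ and $P^*=R\Hom_{\F[[H]]}(P,\F[[H]])$. The homology of $P$ is degenerate by (i). The $H_k$-homology of $P^*$ is the contragredient of that of $P$. Apply (ii) twice, using the involution $[X]\mapsto[-X]$ and the fact that $\xi^{-1}$ is regular if $\xi$ is. We find that $P^*$ has degenerate cohomology. Finally $\Ext^i(M,\cO_\F[[H]])/p$ embeds in $H^i(P^*)$.
\end{proof}

We let $\cQ$ be the quotient of the category of admissible $\F$-representations of $H$ by the degenerate ones.

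\subsection{Eigenspaces and generalized eigenspaces}

\begin{prop}\label{prop:frob}
Let $\sigma$ be an admissible representation of $H$, and let $\m$ be an ideal of a commutative ring $\T$ acting on $\sigma$ by $H$-endomorphisms. Suppose that $\sigma[\m]$ is $\xi$-null. Given $\epsilon$, there are $R$ and $\kappa>0$ with the following property. For $k\gg0$, every vector of $\sigma[\m^{\lfloor\kappa p^k\rfloor}]\otimes\Ob$ on which $H_{k-R}$ acts by $\xi_k$ is killed by $p^\epsilon$.
\end{prop}

\begin{proof}
Let $\xi\equiv1\bmod p$ on $p^{a_0}\cO_D$, and choose $a$ with $p^{a-a_0}\ge2pN$. Choose $\Delta$ for $\sigma[\m]$, $a$ and $\epsilon$, supported in $p^{-R}\cO_D$. Put $q=p^{R+a}$. Fix $k_0$ so large that \eqref{eq:ab} holds, $p^{k_0-R}>q$, and $\Delta_{k_0}$ kills $\sigma[\m]^{H_{k_0+a}}\otimes\Ob$. The annihilator of this space in $\Ob[H_{k_0-R}/H_{k_0+a}]$ is defined over $\F_p$. Hence we may replace $\Delta$ by an element of $\F_p[p^{-R}\cO_D]$ that has the same property at $k_0$ and still satisfies $\val\xi(\Delta)<\epsilon$.

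Let $\Lambda=\F_p[[H_{k_0-R}]]$, with augmentation ideal $\n$. Commutators of $H_{k_0-R}$ lie in $H_{2(k_0-R)}$, so $[\Lambda,\n^j]\subseteq\n^{j+q}$ for all $j$. Let $J$ be the ideal of $\T\otimes\Lambda$ generated by $\m$ and $\n^q$. Then $[\Delta_{k_0},J]\subseteq J^2$, and $\Delta_{k_0}$ kills $\sigma[J]$ by \eqref{eq:levels}. It follows that
\begin{equation}\label{eq:drop}
\Delta_{k_0}\,\sigma[J^{i+1}]\subseteq\sigma[J^i]\quad\text{for all }i\ge0.
\end{equation}

We claim that $E_l=(\Delta_{k_0})^{p^l}-\Delta_{k_0+l}$ lies in $\n^{qp^{l-1}}$ for $l\ge1$. By Jacobson's formula, $(\sum x_i)^p-\sum x_i^p$ is a linear combination of iterated commutators of length $p$ in the $x_i$. Write $\Delta_{k_0}=\sum x_i$, with each $x_i$ an $\F_p$-multiple of a group element. Then $\Delta_{k_0+l}=\sum x_i^{p^l}$, and $\mathrm{ad}(x_i^{p^l})=\mathrm{ad}(x_i)^{p^l}$ raises the $\n$-adic order by at least $qp^l$. Hence
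\[
(\Delta_{k_0+l})^p-\Delta_{k_0+l+1}\in\n^{qp^l}\qquad(l\ge0).
\]
This gives the claim for $l=1$. If it holds for $l$, then $E_l^p$ and all commutators of length $p$ in $E_l$ and $\Delta_{k_0+l}$ lie in $\n^{qp^l}$. So it holds for $l+1$.

Let $k=k_0+l$. By \eqref{eq:drop} and the claim, $\Delta_k$ kills $\sigma[J^{p^{l-1}}]$. Put $\kappa=\frac12p^{-k_0-1}$ and let $x$ be a vector as in the statement. It is fixed by $H_{k+a_0}$, so it is killed by the $Np^{l+a_0-a}$-th power of $\n^q$. Both this exponent and $\kappa p^k$ are at most $\frac12p^{l-1}$. Thus $J^{p^{l-1}}$ kills $x$, and $0=\Delta_kx=\xi(\Delta)x$.
\end{proof}

\section{The local Galois side}

In this section we study the Lubin--Tate tower and prove Theorem \ref{ithm:local}.

\subsection{Scholze's functor}\label{sec:LT}

We work with v-sheaves over $C$; see \cite[\S6--7]{SW} and \cite[Ch.\ II]{FS} for the following facts. Let $B_j=B^{\varphi=p^j}$ be the sheaf of sections of $\cO(j)$ on the Fargues--Fontaine curve for $\Q_p$. For $j\ge1$ there are exact sequences
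\[
0\to B_{j-1}\xrightarrow{\,t\,}B_j\xrightarrow{\,\theta\,}\cO\to0 .
\]
The sheaf $B_1$ is the universal cover of the open unit disc around $1$ in $\mathbb G_m$. We write $\e$ for the projection to the disc, so $\log\e=\theta$.

The curve for $K$ is obtained by tensoring with $K$. Let $\mathcal L$ be the pullback of $\cO(1)$ to it, so that $\mathcal L^j$ has sections $B_j\otimes_{\Q_p}K$. The section $t$ of $\mathcal L$ has one simple zero for each embedding $K\to C$. Let $\infty$ be the zero given by the inclusion. A bar denotes the fibre at $\infty$, where $\mathcal L$ is trivialized by $\theta$.

Let $\cE$ be the stable bundle of rank $n$ and degree $1$. Then $D=\End(\cE)$ and $D\otimes_KC=\End(\overline\cE)$. Put $W=\Hom(\cO^n,\cE)$. The Lubin--Tate space of infinite level is the perfectoid space
\[
\cM=\{y\in W:\det y\ne0,\ \det\bar y=0\},
\]
on which $(h,g)\in D^\times\times G$ acts by $y\mapsto hyg^{-1}$. For $y\in\cM$ the map $\bar y$ has rank $d$, and $y$ is invertible away from $\infty$.

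Let $\PP\cong\PP^d$ be the space of hyperplanes in $\overline\cE$. The Gross--Hopkins map $z:\cM\to\PP$, $y\mapsto\mathrm{im}\,\bar y$, is a $G$-torsor. The kernel of $\bar y$ is spanned by a unique vector $u(y)$ with last coordinate $1$, and $u$ makes $\cM$ a $D^\times$-torsor over Drinfeld's space $\Omega$. For $y\in\cM$ there is an exact sequence of v-sheaves
\begin{equation}\label{eq:lin}
0\to Dy\to W\xrightarrow{\ w\mapsto\bar w\,u(y)\ }\overline\cE\otimes\cO\to0,
\end{equation}
because $\mathcal End(\cE)$ is a trivial bundle.

Call an open subset of $\PP$ \emph{good} if it is a rational subset of a polydisc in an affine chart, and $z$ reduces over it to a torsor under a compact open subgroup of $G$. At finite level the Gross--Hopkins map is \'etale and partially proper, and it has local sections. So the interiors of good sets cover the Berkovich space of $\PP$.

A smooth $\F_p$-representation $\pi$ of $G$ descends along $z$ to a $D^\times$-equivariant \'etale sheaf $\cF_\pi$ on $\PP$. The functor $\pi\mapsto\cF_\pi$ is exact. Put $\cF^+_\pi=\cF_\pi\otimes\cO^+/p$ and $\cS^i(\pi)=H^i(\PP,\cF_\pi)$.

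\begin{thm}[{\cite[Thms.\ 1.1 and 3.2]{Sch18}}]\label{thm:scholze}
Let $\pi$ be admissible. Then $\cS^i(\pi)$ is an admissible representation of $D^\times$ with a commuting action of $\Gal_K$, and it vanishes for $i>2d$. The map $\cS^i(\pi)\otimes\Ob\to H^i(\PP,\cF_\pi^+)$ is an almost isomorphism.
\end{thm}

A quasi-compact open subset $U\subseteq\PP$ is stable under $H_k$ for $k\gg0$. The equivariant sites of \cite[\S2]{Sch18} make $R\Gamma(U,\cF_\pi)$ and $R\Gamma(U,\cF^+_\pi)$ into complexes of smooth $H_k$-representations.

\begin{rk}\label{rk:dev}
Cover $U$ by finitely many good sets. Over each intersection choose a quasi-compact open $\cU_I\subset\cM$ that is a torsor under a compact open subgroup $G_I\le G$. Let $k\gg0$, let $\chi:H_k\to\Ob^\times$ be a smooth character, and let $i\le d$. By the \v Cech and Hochschild--Serre spectral sequences, $H^i(H_k,R\Gamma(U,\cF_\pi^+)\otimes\chi)$ has a natural filtration with at most $n^2$ steps. Each graded piece is a subquotient of a finite sum of groups
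\[
H^j\bigl(G_I,\pi\otimes H^l(\cU_I/H_k,\chi\otimes\cO^+/p)\bigr).
\]
\end{rk}

\subsection{Cohomology twisted by a character}

For rational $0<\delta\le1/p$ let
\[
\DD=\{x\in\mathbb G_m^d:\val(x_j-1)\ge\delta\text{ for all }j\}.
\]
Let $\widetilde\DD=\{\tilde x\in B_1^d:\e(\tilde x)\in\DD\}$. This is an affinoid perfectoid $\Z_p^d$-torsor over $\DD$, where the $j$-th generator $\gamma_j$ adds $t$ to $\tilde x_j$. By tilting,
\begin{equation}\label{eq:disc}
\cO^+(\widetilde\DD)/p=\Ob[T_1^{1/p^\infty},\dots,T_d^{1/p^\infty}],\qquad x_j^{1/p^i}-1=p^{\delta/p^i}T_j^{1/p^i}.
\end{equation}

\begin{lm}\label{lm:kummer}
Let $\chi:\Z_p^d\to1+\m_{C'}$ be a character. Suppose that for some $j$ we have $\val(\chi(\gamma_j)-\zeta)\le\delta$ for all $\zeta\in\mu_{p^\infty}$. Then $p^{(2d+1)\delta}$ almost kills $H^*(\DD_{C'},\chi\otimes\cO^+/\varpi)$ for every divisor $\varpi\in\cO_{C'}$ of $p$.
\end{lm}

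\begin{proof}
The cohomology is almost that of $\Z_p^d$ with coefficients in the twist of \eqref{eq:disc}. In the tilt, $\gamma_j$ multiplies $x_j$ by an element whose difference from $1$ has valuation $p/(p-1)\ge1+\delta$. So $\Z_p^d$ fixes each $T_j$ in \eqref{eq:disc}. Consider the equivariant map
\[
\bigoplus_\alpha(\cO_{C'}/\varpi)[T_1,\dots,T_d]\,x^\alpha\to\cO^+(\widetilde\DD_{C'})/\varpi,\qquad\alpha\in(\Z[1/p]\cap[0,1))^d.
\]
The $(x-1)^\alpha$ form another basis of the source, and they map to $p^{\delta|\alpha|}T^\alpha$. So the kernel and cokernel are killed by $p^{d\delta}$. On each summand of the source, $\gamma_j$ acts by a $p$-power root of unity. The twisted cohomology of the source is therefore killed by $p^\delta$.
\end{proof}

Fix a norm on $\overline\cE$. For $A\in\End(\overline\cE)$ and $z\in\PP$, let $\mu(A,z)$ be the norm of the induced map $z\to\overline\cE/z$. It vanishes exactly when $z$ is stable under $A$. Let $\mathfrak B(a,\epsilon)$ be the space of characters $\xi$ with $\val(\xi(X)-1)\ge\epsilon$ for all $X\in p^a\cO_D$.

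Every character of $D$ over $C'$ has the form
\[
\xi(X)=\e(\Tr(\Theta X))
\]
for a unique $\Theta\in D\otimes_{\Q_p}B_1(C')=\Hom(\cE,\cE\otimes\mathcal L)$, and $\overline\Theta=A_\xi$. The element $\Theta$ stays bounded as $\xi$ ranges over $\mathfrak B(a,\epsilon)$.

\begin{prop}\label{prop:twist}
Fix a quasi-compact open $\cU\subset\cM$, a space $\mathfrak B=\mathfrak B(a,\epsilon_0)$, a number $\mu_0>0$, and $\epsilon$. For all large $R$, and then all $k\gg0$, the following holds for every $C'$. If $\xi\in\mathfrak B(C')$ satisfies $\mu(A_\xi,z(y))\ge\mu_0$ at all points $y$ of $\cU_{C'}$, and $\varpi\in\cO_{C'}$ divides $p$, then
\[
p^\epsilon\cdot H^*\bigl(\cU_{C'}/H_{k-R},\ \xi_k^{-1}\otimes\cO^+/\varpi\bigr)=0 .
\]
\end{prop}

\begin{proof}
Put $m=k-R$ and $Y=\cU_{C'}/H_m$. This is a quasi-compact open subset of a Drinfeld space of finite level. Let $L$ be the coefficient sheaf in the statement. Fix $\delta$ with $(d+1)(2d+1)\delta<\epsilon$. We give sections of bundles on the curve their usual Banach norms, chosen invariant under $\cO_D^\times$. All estimates are meant at each geometric point. They are uniform in the point, in $C'$ and in $\xi$.

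\emph{Step 1: a family of small polydiscs.} For $x\in\DD$ write $\log x$ for the vector $(\log x_1,\dots,\log x_d,0)$. Let $s\ge0$. Given $y\in\cU$, put
\[
u'=u(y)+p^{m+s}\log x .
\]
For large $m$ this lies in a fixed quasi-compact open subset of $\Omega$. By \eqref{eq:lin} and quasi-compactness, there is v-locally a $w\in W$ with $\bar wu'=-\bar y\log x$, whose norm is at most a constant independent of $m$ and $s$. Then $y'=y+p^{m+s}w$ satisfies $\bar y'u'=0$, so $y'\in\cU$ for large $m$.

Another choice of $w$ gives $hy'$ with $h\in D^\times$ and $(h-1)y'=O(p^{m+s})$. Since $D$ is a division algebra and $\cU$ is bounded away from $0$, we get $h-1=O(p^{m+s})$. Fix $s$ so large that this forces $h\in H_m$; it does not depend on $R$ or $k$. We obtain a morphism
\[
\phi:Y\times\DD\to Y,\qquad(y,x)\mapsto y',\qquad\text{with }\phi(y,1)=y.
\]
Thus $H^*(Y,L)$ is a direct summand of $H^*(Y\times\DD,\phi^*L)$, where $\phi^*$ is the pullback of $\cO^+$-modules.

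We will show that $\phi^*L$ satisfies the hypothesis of Lemma \ref{lm:kummer} on $\{y\}\times\DD$, for every rank one geometric point $y$. Points of higher rank give almost isomorphic cohomology. The higher direct images under the projection $Y\times\DD\to Y$ are then almost killed by $p^{(2d+1)\delta}$, and they are almost zero in degrees greater than $d$. The Leray spectral sequence finishes the proof.

\emph{Step 2: the sheaf on one polydisc.} Fix $y$. The pullback of the $H_m$-torsor $\cU\to Y$ to $\{y\}\times\DD$ consists of points $y'=y+p^mw$, with $w$ bounded and $\bar y'u'=0$. Write $o(1)$ for a quantity tending to $0$ as $k\to\infty$ with $R$ fixed. Then
\[
\bar w\,u(y)=-p^s\bar y\log x+o(1).
\]
The map $ty^{-1}:\cE\to\mathcal L^{\oplus n}$ has no poles. It vanishes at the zeros of $t$ other than $\infty$. Its fibre at $\infty$ is $u(y)\otimes\lambda$, where $\lambda$ is a linear form on $\overline\cE$ with kernel $z(y)$. Define
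\[
f(w)=p^{-R}\Tr(\Theta\,w\,ty^{-1})\in B_2 .
\]
Writing $\bar y_j$ for the $j$-th column of $\bar y$, we find
\[
\theta f(w)=p^{-R}\lambda(A_\xi\bar w\,u(y))=\sum_{j=1}^db_j\log x_j+o(1),\qquad b_j=-p^{s-R}\lambda(A_\xi\bar y_j).
\]

Choose constants $\eta_j\in B_1$ with $\theta\eta_j=b_j$. On the fibre product of our torsor with $\widetilde\DD$, the element $f(w)-\sum\eta_j\tilde x_j$ of $B_2$ has image $o(1)$ under $\theta$. So v-locally
\[
f(w)-\sum\eta_j\tilde x_j=t\beta+o(1),\qquad\beta\in B_1 .
\]
Multiplication by $t$ is bounded below, so $\beta$ is unique up to $o(1)$. Hence for $k\gg0$, $\e(\beta)$ is a well-defined unit of $\cO^+/p$.

An element $h=1+p^mX$ of $H_m$ replaces $w$ by $w+Xy+o(1)$. It therefore adds $p^{-R}\Tr(\Theta X)+o(1)$ to $\beta$, and it multiplies $\e(\beta)$ by $\xi_k(h)$. The element $\gamma_j$ multiplies $\e(\beta)$ by $\e(\eta_j)^{-1}$. Thus $\e(\beta)$ identifies $\phi^*L$ on $\{y\}\times\DD$ with $\chi\otimes\cO^+/\varpi$, where $\chi(\gamma_j)=\e(\eta_j)^{\pm1}$.

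The columns $\bar y_1,\dots,\bar y_d$ form a basis of $z(y)$. By quasi-compactness of $\cU$, we have $\max|b_j|\ge c\,\mu_0|p^{s-R}|$ for a constant $c>0$. This tends to infinity with $R$, and $\log\chi(\gamma_j)=\pm b_j$. On the other hand, $\log$ is bounded on the set of elements within distance $|p^\delta|$ of $\mu_{p^\infty}$. So Lemma \ref{lm:kummer} applies for large $R$.
\end{proof}

\subsection{Cohomology below the middle degree}

We now turn this vanishing result into group algebra operators.

\begin{prop}\label{prop:ann}
Let $\xi^\circ$ be a character over $C$ with $\xi^\circ\equiv1\bmod p$ on $p^a\cO_D$. Let $\Sigma\subset\PP$ be a hypersurface, no point of which is stable under $A_{\xi^\circ}$. Given $\epsilon$, there are a quasi-compact open $U\supset\Sigma$ and $\Delta\in\Ob[D]$ with $\val\xi^\circ(\Delta)<\epsilon$ such that the following holds. For every quasi-compact open $\cU\subset z^{-1}(U)$ and $k\gg0$, the operator $\Delta_k$ kills $H^*(\cU/H_{k+a},\cO^+/p)$.
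\end{prop}

\begin{proof}
It suffices to achieve $\val\xi^\circ(\Delta)<(2N+3)\epsilon$ for all small $\epsilon$. Let $X_1,\dots,X_N$ be a $\Z_p$-basis of $p^a\cO_D$, and put $\Gamma_\infty=\bigoplus\Z[1/p]X_i$. Let $\mathbb X$ be the perfectoid torus with $\cO^+(\mathbb X)/p=\Ob[\Gamma_\infty]$ and coordinates $x_i=[X_i]$. The spaces $\mathfrak B=\mathfrak B(a,\epsilon)\subset\mathfrak B'=\mathfrak B(a,\epsilon^2/4)$ are rational subsets of $\mathbb X$, and $\xi^\circ\in\mathfrak B$.

\emph{Step 1: choice of the operator.} The matrices that stabilize some point of $\Sigma$ form a Zariski closed set. Choose a polynomial $P$ that vanishes on it but not at $A_{\xi^\circ}$. After scaling, $\xi\mapsto P(A_\xi)$ lies in $\cO^+(\mathfrak B')$. Choose $j$ with $p^{-j}\val P(A_{\xi^\circ})<\epsilon/2$. Apply the approximation lemma \cite[Cor.\ 6.7(i)]{Sch12} and take a $p^j$-th root in the tilt. This gives $g\in\cO^+(\mathfrak B')$ with
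\[
\min(\val g(\xi),1)=\min(p^{-j}\val P(A_\xi),1)\quad\text{for all }\xi\in\mathfrak B'.
\]
As in \eqref{eq:disc}, $g\bmod p$ is a finite sum $\sum c_\alpha T^\alpha$, where $(x-1)^\alpha=p^{\epsilon^2|\alpha|/4}T^\alpha$. The terms with $|\alpha|\ge2/\epsilon$ vanish modulo $p$ on $\mathfrak B$. Put
\[
\Delta'=\sum_{|\alpha|<2/\epsilon}c_\alpha\,p^{\epsilon/2-\epsilon^2|\alpha|/4}(x-1)^\alpha\in\Ob[\Gamma_\infty].
\]
Then $\xi(\Delta')=p^{\epsilon/2}g(\xi)$ on $\mathfrak B$. So $\val\xi^\circ(\Delta')<\epsilon$, while $\xi(\Delta')=0$ if $\xi\in\mathfrak B$ and $\val P(A_\xi)\ge p^j$.

Let $\mathfrak B_1\subset\mathfrak B$ be the locus $\val P(A_\xi)\le p^j$. The function $\mu(A_\xi,z)$ is continuous on the compact Berkovich space of $\mathfrak B_1\times\PP$, and it has no zero on $\mathfrak B_1\times\Sigma$. So it is at least some $\mu_0>0$ on $\mathfrak B_1\times U$, for a suitable quasi-compact open $U\supset\Sigma$.

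\emph{Step 2: annihilation.} Given $\cU$, take $R$ large and then $k\gg0$. Put $\Gamma'=\bigoplus\Z X_i$ and $\Gamma=p^{-R-a}\Gamma'$, so that $\Delta'\in\Ob[\Gamma]$ and $\Gamma/\Gamma'\cong H_{k-R}/H_{k+a}$. Then $Q=R\Gamma(\cU/H_{k+a},\cO^+/p)$ is a complex of $\Ob[\Gamma/\Gamma']$-modules. Consider the complex of sheaves
\[
\mathcal K=Q\otimes^L_{\Ob[\Gamma]}\cO^+_{\mathbb X}/p
\]
on the topological space of $\mathbb X$. This space is spectral of dimension $N$, so it has cohomological dimension at most $N$ \cite{Schei}. Thus $R\Gamma(\mathbb X,\mathcal K)$ is almost $Q\otimes_{\Ob[\Gamma]}\Ob[\Gamma_\infty]$, which has $Q$ as a direct summand.

We claim that $p^\epsilon\Delta'$ almost kills the cohomology of every stalk of $\mathcal K$. It follows that $\Delta=p^\epsilon(p^\epsilon\Delta')^{N+1}$ kills $H^*(Q)$, as required.

After a faithfully flat extension, a stalk is almost $R\Gamma(\Gamma,Q\otimes\xi^{-1})[N]$ for some $\xi\in\mathbb X(C')$. On it $\Ob[\Gamma]$ acts through $\xi$. There are three cases.
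\begin{itemize}
\item If $\xi\notin\mathfrak B$, then $\val(\xi(X_i)-1)<\epsilon$ for some $i$. Since $X_i$ acts trivially on $Q$, the cohomology is killed by $p^\epsilon$.
\item If $\xi\in\mathfrak B\setminus\mathfrak B_1$, then $\xi(\Delta')=0$.
\item If $\xi\in\mathfrak B_1$, let $\varpi$ generate the ideal $(p,\xi(X_1)-1,\dots,\xi(X_N)-1)$. The Koszul complex $R\Gamma(\Gamma',\xi^{-1}\bmod p)$ has $N+1$ cohomology groups, each a sum of copies of $\xi^{-1}\bmod\varpi$. So the stalk is almost an extension of $N+1$ complexes, each a sum of shifts of
\[
R\Gamma(\cU_{C'}/H_{k-R},\xi_k^{-1}\otimes\cO^+/\varpi).
\]
Apply Proposition \ref{prop:twist} with $\epsilon/(N+1)$ in place of $\epsilon$.\qedhere
\end{itemize}
\end{proof}

\begin{thm}\label{thm:low}
If $\pi$ is admissible and $i<d$, then $\cS^i(\pi)$ is degenerate. In particular, $\cS^d$ is left exact as a functor to $\cQ$.
\end{thm}

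\begin{proof}
Let $\xi^\circ$ be regular. Let $\Sigma$ be the hypersurface given by Theorem \ref{thm:lef} for the finite set of hyperplanes stable under $A_{\xi^\circ}$. Fix $\epsilon$ and $a$, which we may take to be large. Let $c$ be as in Lemma \ref{lm:AR}(iv) for $R\Gamma(\PP,\cF_\pi)$. Take $U$ and $\Delta$ from Proposition \ref{prop:ann}, applied with $a+c$.

Any $x\in\cS^i(\pi)^{H_{k+a}}$ lifts to $H^i(H_{k+a+c},R\Gamma(\PP,\cF_\pi))$. By Remark \ref{rk:dev}, for $k\gg0$ the operator $\Delta_k^{n^2}$ kills $H^i(H_{k+a+c},R\Gamma(U,\cF^+_\pi))$. So $\Delta_k^{n^2}x$ has zero image in $H^i(U,\cF_\pi^+)$. By Theorems \ref{thm:scholze} and \ref{thm:lef} we get $p^\epsilon\Delta_k^{n^2}x=0$. As $\epsilon$ is arbitrary, $\cS^i(\pi)$ is $\xi^\circ$-null. The last assertion follows from the long exact cohomology sequence.
\end{proof}

\subsection{Non-degeneracy in the middle degree}

Fix $y^\circ\in\cM(C)$. Write $z^\circ=z(y^\circ)$ and $u(y^\circ)=(u_1,\dots,u_d,1)$.

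\begin{lm}\label{lm:nilp}
There is a map $\Psi:\cE\to\mathcal L^{\oplus n}$ such that the matrix $E=\Psi y^\circ$ is strictly upper-triangular and $\Theta^\circ=y^\circ\Psi$ has regular nilpotent fibre at $\infty$. The only hyperplane stable under this fibre is $z^\circ$.
\end{lm}

\begin{proof}
Define $E\in M_n(B_1(C))$ as follows. For $i<d$ choose entries with $\theta E_{i,i+1}=1$ and $\theta E_{i,n}=-u_{i+1}$. Put $E_{d,n}=t$, and let all other entries be zero. Then $\overline Eu(y^\circ)=0$. The fibre of $t(y^\circ)^{-1}$ at $\infty$ is $u(y^\circ)\otimes\lambda$ with $\lambda\ne0$, so $\Psi=E(y^\circ)^{-1}$ has no pole.

Clearly $\Theta^\circ=y^\circ E(y^\circ)^{-1}$ is nilpotent. The only non-zero entry of $E^d$ is in position $(1,n)$, and it is $t$ times a section with value $1$ at $\infty$. So the fibre of $(\Theta^\circ)^d$ is $\bar y_1^\circ\otimes\lambda\ne0$. Hence $\overline{\Theta^\circ}$ is regular nilpotent. Its only stable hyperplane is its image, which lies in $z^\circ$ and so equals $z^\circ$.
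\end{proof}

Let $\xi^\circ$ be the regular character attached to $\Theta^\circ$. Let $G'\le G$ be a small compact open subgroup. Over a small closed polydisc around $z^\circ$ there is an affinoid perfectoid $G'$-torsor $\cU\subset\cM$ containing $y^\circ$. Choose affine coordinates in which this polydisc is $\DD$, with $\delta=1/p$ and $z^\circ=(1,\dots,1)$. Let $Z\subset\DD$ be given by $|x_j-1|<|p^\delta|$ for all $j$. It is closed in $\PP$, and its complement is quasi-compact. We use the same letter for its preimages.

\begin{lm}\label{lm:local}
The group $H^i_Z(\cU,\cO^+/p)$ is almost zero for $i\ne d$. For every open neighbourhood $\mathcal V$ of $y^\circ$ there is $\omega\in H^d_Z(\cU,\cO^+/p)$ such that $p^{1/2}\omega\ne0$, and such that $\omega$ is killed by every element of $\cO^+(\cU)$ that vanishes modulo $p$ on $\mathcal V$.
\end{lm}

\begin{proof}
Let $Z'\subset Z$ be defined in the same way by a smaller concentric polydisc. Take it so small that its preimage in $\cU$ is a finite disjoint union of $G'$-translates of a subset of $\mathcal V$. It suffices to show that $H^d_{Z'}(\cU,\cO^+/p)\to H^d_Z(\cU,\cO^+/p)$ is not killed by $p^{1/2}$. By symmetry the same is then true on the summand supported in $\mathcal V$.

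The space $\cU\times_\DD\widetilde\DD$ is a pro-finite-\'etale cover of both affinoid perfectoid spaces $\cU$ and $\widetilde\DD$. On $\cO^+/p$ both projections are almost faithfully flat. The \v Cech complexes that compute cohomology with support in $Z$ and $Z'$ are compatible with these base changes. So we may prove both assertions on $\widetilde\DD$.

There, by \eqref{eq:disc}, cohomology with support in $Z$ is almost concentrated in degree $d$, with basis $T^{-\alpha}$ for $\alpha\in\Z[1/p]_{>0}^d$. The preimage of $Z'$ contains $\{|T_j|<|p^r|\ \forall j\}$ for some $r$. Hence the image of $H^d_{Z'}$ almost contains $p^{r|\alpha|}T^{-\alpha}$. Take $\alpha$ small.
\end{proof}

\begin{thm}\label{thm:nondeg}
Let $\Pi\ne0$ be an admissible representation of $G$ that is injective over some compact open subgroup. Let $\m$ be an ideal of a commutative ring acting on $\Pi$ by $G$-endomorphisms, such that every vector is killed by a power of $\m$. Then $\cS^d(\Pi[\m])$ is not degenerate.
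\end{thm}

\begin{proof}
Put $\sigma=\cS^d(\Pi)$. Admissible representations are artinian, so $\Pi[\m]$ and $\sigma[\m]$ are cut out by finitely many elements of $\m$. By Theorem \ref{thm:low} it suffices to show that $\sigma[\m]$ is not $\xi^\circ$-null. Suppose that it is, and take $R$ and $\kappa$ from Proposition \ref{prop:frob} with $\epsilon=1/8$. We may increase $R$. We choose $G'$ above so small that $\Pi|_{G'}$ contains the regular representation $C^0(G',\F_p)$.

\emph{Step 1: reduction to cohomology with support.} Put $\mathcal H=H^d_Z(\cU,\cO^+/p)$. By Lemma \ref{lm:local}, $R\Gamma_Z(\PP,\cF_\Pi^+)$ is almost concentrated in degrees at least $d$, with lowest cohomology $(\Pi\otimes\mathcal H)^{G'}$. Use a superscript $\xi_k^\circ$ for eigenspaces of $H_{k-R}$. Up to almost isomorphism we have maps
\[
\bigl((\Pi\otimes\mathcal H)^{G'}\bigr)^{\xi_k^\circ}\to H^d\bigl(H_{k-R},R\Gamma(\PP,\cF^+_\Pi)\otimes(\xi^\circ_k)^{-1}\bigr)\to(\sigma\otimes\Ob)^{\xi_k^\circ}.
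\]
The first kernel is a quotient of the twisted cohomology of $\PP\setminus Z$ in degree $d-1$. On $\PP\setminus Z$ the function $\mu(A_{\xi^\circ},\cdot)$ is bounded below by Lemma \ref{lm:nilp}, so Proposition \ref{prop:twist} and Remark \ref{rk:dev} apply. The second kernel is a quotient of the twisted cohomology of $\tau_{<d}R\Gamma(\PP,\cF_\Pi)$, so Theorem \ref{thm:low} and Lemma \ref{lm:formal}(iii) apply. Fix $R$ so large that both kernels are killed by $p^{1/8}$ for $k\gg0$.

To contradict Proposition \ref{prop:frob}, it now suffices to find, for $k\gg0$, a $\xi_k^\circ$-eigenvector in $(\Pi\otimes\mathcal H)^{G'}$ that is killed by $\m^{\lfloor\kappa p^k\rfloor}$ but not by $p^{1/2}$.

\emph{Step 2: a subgroup of small level.} Let $\m^r$ kill the finite-dimensional space $\Pi^{G_2}$. If $\n$ is the augmentation ideal of $G_2$, then $\m^r\Pi[\n^{i+1}]\subseteq\Pi[\n^i]$. By \eqref{eq:levels}, $\m^{rNp^l}$ kills $\Pi^{G_l}$ for every $l\ge2$.

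Let $b=\mathrm{diag}(p^j,p^{2j},\dots,p^{nj})$ and $\mathfrak j=p^{c-j}\,bM_n(\cO_K)b^{-1}$. Since $E$ is strictly upper-triangular, $p^{-j}b^{-1}Eb$ is bounded independently of $j\ge0$. So we can fix $c$ such that, for all $j$,
\[
\e(\Tr(EY))\equiv1\bmod p\qquad\text{for all }Y\in\mathfrak j.
\]
Now fix $j$ with $rNp^{c-j}\le\kappa$. For $k\gg0$ the group $J_k=1+p^k\mathfrak j=bG_{k+c-j}b^{-1}$ lies in $G'$, and $\m^{\lfloor\kappa p^k\rfloor}$ kills $\Pi^{J_k}=b\,\Pi^{G_{k+c-j}}$.

\emph{Step 3: the eigenvector.} Define a unit of $\cO^+(\cM)$ by
\[
f_k(y)=\e\bigl(-p^{-k}\Tr(\Psi y)\bigr).
\]
It satisfies
\[
\frac{f_k((1+p^kX)y)}{f_k(y)}=\e(-\Tr(\Psi Xy)),\qquad\frac{f_k(y(1+p^kY))}{f_k(y)}=\e(-\Tr(\Psi yY)).
\]
The right-hand sides do not depend on $k$. At $y^\circ$ they equal $\xi^\circ(X)^{-1}$ and $\e(-\Tr(EY))$. Choose a neighbourhood $\mathcal V$ of $y^\circ$ on which they are constant modulo $p$, for all $X\in p^{-R}\cO_D$ and $Y\in\mathfrak j$. Let $\omega$ be as in Lemma \ref{lm:local}.

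For $k\gg0$ the class $\omega$ is fixed by $H_{k-R}$ and $J_k$. Then $f_k\omega\in\mathcal H$ is fixed by $J_k$, and $H_{k-R}$ acts on it by $\xi_k^\circ$. The element
\[
\sum_{g\in G'/J_k}g\mathbf 1_{J_k}\otimes g(f_k\omega)\in(C^0(G',\F_p)\otimes\mathcal H)^{G'}\subseteq(\Pi\otimes\mathcal H)^{G'}
\]
is therefore a $\xi_k^\circ$-eigenvector. It is killed by $\m^{\lfloor\kappa p^k\rfloor}$ by Step 2. It is not killed by $p^{1/2}$, because the $g\mathbf 1_{J_k}$ are linearly independent.
\end{proof}

\section{Local-global compatibility}

In this section we fix a global datum and prove Theorems \ref{ithm:main} and \ref{ithm:typic}.

\subsection{Automorphic forms and Shimura varieties}\label{sec:inputs}

Let $\cP$ consist of almost all places of $F$ that are split over $F^+$. We require that each $x\in\cP$ is prime to $p$, that $\rbar$ is unramified at $x$, and that $U^v$ has $\GL_n(\cO_{F_x})$ as a direct factor acting trivially on $V$. Let $\T=\cO_\F[T_x^{(j)}:x\in\cP,\ 1\le j\le n]$ be generated by the standard Hecke operators, and put
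\[
P_x(X)=X^n+\sum_{j=1}^n(-1)^j(\mathbf Nx)^{\binom j2}T_x^{(j)}X^{n-j}.
\]
We define $\m=\m_{\rbar}$ by requiring $P_x\bmod\m$ to be the characteristic polynomial of a geometric Frobenius element at $x$ under $\rbar$. (The normalization of \cite{HLM} is dual to this.)

Let $\bG'$ be the inner form of $\bG$ with $\bG'(F_v^+)=D^\times$ and signature $(d,1)$ at one real place, which agrees with $\bG$ at all other places \cite[\S2]{Clo}. It defines Shimura varieties of abelian type, which are projective of dimension $d$ over $F$. Choose a neat open normal subgroup $U'\le U^v$ that acts trivially on $V$ and is unchanged at $\cP$. Let $\Sh_k$ be the Shimura variety of level $H_kU'$. We use three known results.

\smallskip
(A) \emph{Uniformization} \cite[First Main Theorem]{Var}. Over $C$ there is an isomorphism
\[
\varprojlim\Sh_k\cong\bigl(\cM\times\bG(F^+)\backslash\bG(\A_{F^+}^\infty)/U'\bigr)/G,
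\]
compatible with $D^\times$, with the Weil group of $K$, and with all Hecke operators away from $v$. The reference treats the groups of similitudes. Its Shimura datum factors through $\bG'$, and our statement is obtained by passing to a fibre of the similitude character. Pushing forward to $\PP$, as in \cite[\S6]{Sch18} and \cite[Thm.\ 1.1]{Liu}, gives equivariant isomorphisms
\begin{equation}\label{eq:unif}
\cS^i(S(U',\F))\cong\varinjlim_kH^i(\Sh_{k,\overline F},\F).
\end{equation}

(B) \emph{Galois representations.} Let $V_\lambda$ be the algebraic representation of $D^\times$ over $\overline\Q_p$ with highest weight $\lambda=(\lambda_\iota)_{\iota:K\to\overline\Q_p}$. Let $\psi:\T\to\overline\Q_p$ occur in the semisimple $\T$-module $H^*(\Sh_{2,\overline F},V_\lambda)$. Then there is $r_\psi:\Gal_F\to\GL_n(\overline\Q_p)$ with Frobenius polynomials $\psi(P_x)$, whose $\iota$-labelled Hodge--Tate weights at $w$ are $\lambda_{\iota,i}+n-i$.

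Indeed, $\psi$ also occurs in $\ell$-adic cohomology for $\ell\neq p$. The Hochschild--Serre spectral sequence of the uniformization (\cite{Har}, \cite[\S4.5]{Far}) then shows that it occurs in automorphic forms of weight $\lambda$ on $\bG$. For such forms the assertion is \cite[Cor.\ 5.3]{Lab} combined with \cite{CH}; see \cite[Thm.\ 7.2.1]{EGH}.

(C) \emph{The Eichler--Shimura relation} \cite{DHKZ}. For almost all $x\in\cP$, the operator $P_x(\mathrm{Frob}_x)$ vanishes on $H^*(\Sh_{k,\overline F},\Z/p^l)$ for all $k$ and $l$.

\begin{rk}
The opposite sign conventions for canonical models, or for the action of $G$ on $\cM$, would replace $\rhobar$ in Theorem \ref{thm:typic} by a fixed Tate twist of its dual. This has no effect on Theorem \ref{thm:main}.
\end{rk}

\subsection{Two lemmas on algebraic groups}

In this subsection the ground field is algebraically closed of characteristic zero.

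\begin{lm}\label{lm:rank}
There is a proper Zariski closed subset of $\A^n_\Q$ with the following property. If an algebraic subgroup $\cG\le\GL_n$ acts irreducibly and contains a cocharacter whose weights $\nu\in\Z^n$ lie outside this subset, then $\cG$ has rank $n$.
\end{lm}

\begin{proof}
We may require the weights to be distinct, and we may take the cocharacter to be diagonal. The group $\cG^\circ$ is reductive. Its irreducible constituents are coordinate blocks, which $\cG$ permutes transitively. The Lie algebra of its diagonal torus is $\mathfrak z\oplus\mathfrak t'$, where $\mathfrak z$ is central and $\mathfrak t'$ belongs to the derived group. Write $\nu=\nu'+\nu''$, with $\nu'\in\mathfrak z$ constant on each block and $\nu''\in\mathfrak t'$ of trace zero on each block.

Up to conjugacy, $\GL_n$ has finitely many connected semisimple subgroups. So there are finitely many possibilities for the blocks, for $\mathfrak t'$, and for the permutation group of the blocks. For $\nu$ outside a proper closed set, $\nu''$ lies in no possible $\mathfrak t'$ other than the whole blockwise trace zero space, and $\nu'$ generates the permutation module. Then $\dim(\mathfrak z\oplus\mathfrak t')=n$.
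\end{proof}

In the next lemma $r$ may be induced. This is not allowed in \cite[Thm.\ 1.7]{FN}.

\begin{lm}\label{lm:BLR}
Let $r$ be an irreducible $n$-dimensional representation of a group, whose image has Zariski closure of rank $n$. Let $r'$ be a finite-dimensional representation such that the characteristic polynomial of $r(g)$ kills $r'(g)$ for all $g$. Then $r'$ is a direct sum of copies of $r$.
\end{lm}

\begin{proof}
Replace the group by the Zariski closure $\cG$ of its image under $r\oplus r'$. Let $T$ be a maximal torus, with weights $\chi_1,\dots,\chi_n$ on $r$. These are independent, and by hypothesis every weight of $r'$ is one of them. The normalizer of $T$ permutes them transitively, since $r$ is irreducible and $r(\cG^\circ)$ is a Levi subgroup. So they all have the same multiplicity $m$ in $r'$.

Let $g$ normalize $T$ and fix $\chi_i$. Multiply $g$ by an element of $T$ on which $\chi_i$ is generic and the other $\chi_j$ are trivial. The hypothesis then shows that every eigenvalue of $g$ on the $\chi_i$-space of $r'$ equals its eigenvalue on the $\chi_i$-space of $r$. Hence $\tr r'(g)=m\tr r(g)$ for all $g$ normalizing $T$. Every semisimple element of $\cG$ normalizes a maximal torus, so $r'$ has semisimplification $r^m$.

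It remains to exclude that $r'$ is a non-split extension of $r$ by $r$. In that case the unipotent radical of $\cG$ is a non-zero $\cG$-stable subspace of the semisimple module $\End(r)$. Let $e$ be an equivariant projection onto this subspace. In each coset of $T$ in its normalizer, the generic element has distinct eigenvalues on $r$. So such elements are dense in $\cG$, and their images span $\End(r)$.

Choose such a $g$ with $e(r(g))\ne0$, and replace it by its semisimple part. It commutes with the unipotent element $e(r(g))$ of $\cG$. Their product is not semisimple on $r'$. But it is killed by the separable characteristic polynomial of $r(g)$, a contradiction.
\end{proof}

\subsection{Proof of the main theorem}

\begin{prop}\label{prop:typic}
Let $\Gal_F$ act on $\cS^d(S(U',\F))[\m]$ through \eqref{eq:unif}. In the category $\cQ$, this action factors through $\rbar:\F[\Gal_F]\twoheadrightarrow M_n(\F)$.
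\end{prop}

\begin{proof}
Put $\Lambda=\cO_\F[[H]]$. Let $P$ be the chain complex of the compact manifold $\Sh_2(\mathbb C)$ with coefficients in $\Lambda$. It is perfect, with homology $M_j=\varprojlim_kH_j(\Sh_k,\cO_\F)$. On homology we use the transposed action of $\T[\Gal_F]$. By \eqref{eq:unif} there are exact sequences
\begin{equation}\label{eq:uct}
0\to M_j/p\to\cS^j(S(U',\F))^\vee\to M_{j-1}[p]\to0 .
\end{equation}
By Theorem \ref{thm:low}, $M_j$ is degenerate for $j<d$.

Let $P^*=R\Hom_\Lambda(P,\Lambda)$. Poincar\'e duality gives $H^j(P^*)\cong M_{2d-j}$, cf.\ \cite{CE}. By biduality, the kernel $M'$ of the evaluation map
\[
M_d\to\Hom_\Lambda(H^d(P^*),\Lambda)
\]
has a finite filtration by subquotients of the modules $\Ext^i_\Lambda(M_{d-i},\Lambda)$ with $i>0$. So $M'$ is degenerate by Lemma \ref{lm:formal}(iv).

Fix one embedding $\iota$. Call $\lambda$ \emph{general} if $(\lambda_{\iota,i}+n-i)_i$ avoids the closed set of Lemma \ref{lm:rank}. We claim that $\Lambda$ acts faithfully on the sum of the $V_\lambda$ with $\lambda$ general, and hence also on the sum of their duals.

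Embed $H$ in $H'=\prod_\iota(1+p^2M_n(\overline\Z_p))$. Let $f_\lambda$ be the highest weight matrix coefficient of $V_\lambda$. It is a product of powers of leading principal minors, so $f_\lambda\equiv1\bmod p$ on $H'$. The functions $h\mapsto f_\lambda(h_1hh_2)$, for $h_1,h_2\in H'$ and all dominant $\lambda$, span all polynomial functions on $H$. These are dense in the continuous functions. For a suitable dominant $\nu$, the weight $\lambda+p^j\nu$ is general for all large $j$. As $f_{\lambda+p^j\nu}=f_\lambda f_\nu^{p^j}$ tends uniformly to $f_\lambda$, the claim follows.

Let $\overline M$ be the image of the natural map
\[
(M_d)_\m\to\prod_{\lambda\text{ general}}\Hom\bigl(V_\lambda^*,H_d(P\otimes_\Lambda V_\lambda^*)\bigr),
\]
and note that $H_d(P\otimes_\Lambda V_\lambda^*)$ is dual to $H^d(\Sh_2,V_\lambda)$. If $x$ lies in the kernel and $\varphi\in H^d(P^*)$, then $\varphi(x)\in\Lambda$ kills every general $V_\lambda^*$. By the claim the kernel lies in $M'$, so it is degenerate. Together with \eqref{eq:uct}, this gives a $\Gal_F$-equivariant isomorphism in $\cQ$ between $\cS^d(S(U',\F))[\m]$ and $(\overline M/\m)^\vee$.

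For general $\lambda$, consider the subspace of $H_d(P\otimes_\Lambda V_\lambda^*)$ spanned by the values of elements of $\overline M$. Let $r'$ be the dual of one of its $\T$-eigenspaces, with eigenvalues $\psi$. The representation $r_\psi$ lifts $\rbar$, so it is irreducible. The Zariski closure of its image contains the Hodge--Tate cocharacter, so it has rank $n$ by Lemma \ref{lm:rank}. The relation (C) holds on $M_d$. By Chebotarev's theorem and Lemma \ref{lm:BLR}, $r'$ is a direct sum of copies of $r_\psi$.

Let $\overline\T$ be the closure of the image of $\T$ in $\prod_\psi\overline\Z_p$, the product taken over all these $\psi$. It is a profinite local ring with residue field $\F$. As $\rbar$ is absolutely irreducible, Carayol's theorem \cite{Car} gives a representation $\Gal_F\to\GL_n(\overline\T)$ that specializes to each $r_\psi$. By the previous paragraph, $\overline\T[\Gal_F]$ acts on $\overline M$ through its quotient $M_n(\overline\T)$. The $\Lambda$-submodule $\m\overline M$ is closed, so $\F[\Gal_F]$ acts on $\overline M/\m$ through $M_n(\F)$.
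\end{proof}

\begin{thm}\label{thm:typic}
There is a non-zero object $\tau$ of $\cQ$ and a $\Gal_K$-equivariant isomorphism $\cS^d(\pi(\rbar))\cong\rhobar\otimes_\F\tau$ in $\cQ$.
\end{thm}

\begin{proof}
The representation $\pi(\rbar)$ is the common kernel of finitely many endomorphisms of $S(U',\F)\otimes V$. These are the $u-1$ for $u\in U^v/U'$, together with finitely many elements of $\m$. By Theorem \ref{thm:low},
\[
\cS^d(\pi(\rbar))\cong\bigl(\cS^d(S(U',\F))[\m]\otimes V\bigr)^{U^v/U'}\quad\text{in }\cQ .
\]
The group $U^v/U'$ acts on $\Sh_k$ over $F$, so the right-hand side is stable under $\Gal_F$. By Proposition \ref{prop:typic} it is an $M_n(\F)$-module in $\cQ$. It therefore has the form $\rbar\otimes_\F\tau$.

The finite groups $\bG(F^+)\cap gU^vG_2g^{-1}$ are trivial, since $G_2$ is torsion-free. So $S(U^v,V)|_{G_2}$ is a finite sum of copies of $C^0(G_2,\F)$. Its direct summand $\Pi=S(U^v,V)_\m$ satisfies the hypotheses of Theorem \ref{thm:nondeg}, and $\Pi[\m]=\pi(\rbar)$. Hence $\tau\ne0$.
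\end{proof}

\begin{thm}\label{thm:main}
The object $\cS^d(\pi(\rbar))$ of $\cQ$ has a simple subobject $s$. For any such $s$, put $\mathbb E=\End_\cQ(s)$ and $L=\Hom_\cQ(s,\cS^d(\pi(\rbar)))$. Then $L$ has finite non-zero dimension over the division ring $\mathbb E$, and
\begin{equation}\label{eq:formula}
\dim_\F\Hom_{\Gal_K}(\sigma,\rhobar)=n\cdot\frac{\dim_{\mathbb E}\Hom_{\Gal_K}(\sigma,L)}{\dim_{\mathbb E}L}
\end{equation}
for every finite-dimensional $\F$-representation $\sigma$ of $\Gal_K$. Consequently Theorem \ref{ithm:main} holds.
\end{thm}

\begin{proof}
Admissible representations are artinian, hence so are all objects of $\cQ$. So a non-zero object has a non-zero socle of finite length. By Theorem \ref{thm:typic},
\[
L\cong\rhobar\otimes_\F\Hom_\cQ(s,\tau),
\]
which gives \eqref{eq:formula}.

The right-hand side of \eqref{eq:formula} is defined in terms of the $G$-representation $\pi(\rbar)$ alone. It does not change when $\pi(\rbar)$ is replaced by a finite multiple. So in Theorem \ref{ithm:main}(i) we have $\dim\Hom(\sigma,\rhobar)=\dim\Hom(\sigma,\rhobar')$ for all $\sigma$. By a theorem of Auslander \cite{Bon}, these dimensions determine a finite-dimensional module over a finite-dimensional algebra. We apply it to the group algebra of a finite quotient of $\Gal_K$, and get $\rhobar\cong\rhobar'$.

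In Theorem \ref{ithm:main}(ii), Theorem \ref{thm:low} gives an equivariant monomorphism $\rhobar\otimes\tau\hookrightarrow\rhobar'\otimes\tau'^{\oplus b}$ in $\cQ$. Applying $\Hom_\cQ(s,\cdot)$, we embed $\rhobar$ in a direct sum of copies of $\rhobar'$. Finitely many copies suffice.
\end{proof}

\appendix
\section{A weak Lefschetz theorem}

The sheaves $\cF_\pi$ have infinite rank and non-compact monodromy, so they do not come from algebraic geometry. In this appendix we prove the Lefschetz theorem for them that was used in Theorem \ref{thm:low}.

\subsection{Statement and setup}

\begin{thm}\label{thm:lef}
Given finitely many points of $\PP(C)$, there is a hypersurface $\Sigma\subset\PP$ that avoids them and has the following property. For every smooth $\F_p$-representation $\pi$ of $G$, every quasi-compact open $U\supset\Sigma$ and every $i<d$, the map $H^i(\PP,\cF_\pi^+)\to H^i(U,\cF_\pi^+)$ is almost injective.
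\end{thm}

Choose homogeneous coordinates $z_i$ that do not vanish at the given points. Consider the functions $|f|/\max_i|z_i|^{\deg f}$, for forms $f$ that do not vanish at these points. They separate the points of the compact Berkovich space of $\PP$. So finitely many of them define a map each of whose fibres lies in the interior of a good set. After taking powers and adding further such forms, we get forms $f_0,\dots,f_M$ of one degree $e$ that span all forms of degree $e$ and include the $z_i^e$.

Let $\Sigma=\{f_0\cdots f_M=0\}$. The functions $f_j/f_0$ embed $\PP\setminus\Sigma$ as a closed subvariety of $\mathbb G_m^M$. Their valuations define a proper map
\[
\rho:\PP\setminus\Sigma\to\R^M .
\]
By construction, every point of $\R^M$ has a neighbourhood whose preimage lies in a good set.

A \emph{weight} is a function $\psi$ on $\R^M$ that is the maximum of finitely many affine functions with slopes in $\Z[1/p]^M$ and rational constant terms. Let $\cO(\psi)$ be the \'etale sheaf of functions $f$ on $\PP\setminus\Sigma$ with $\val f\ge\psi\circ\rho$. It is an invertible $\cO^+$-module.

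\subsection{Local vanishing}

The first lemma is the familiar fact that perfections are almost Cohen--Macaulay.

\begin{lm}\label{lm:CM}
Let $A$ be a smooth affinoid $C^\flat$-algebra of pure dimension $e$, with completed perfection $A_\infty$. Let $\varpi\in C^\flat$ be a pseudouniformizer. Then the local cohomology of $A_\infty^\circ/\varpi$ along a finite set of closed points is almost zero in degrees less than $e$.
\end{lm}

\begin{proof}
By Noether normalization, $A$ is finite projective over a Tate algebra $A_0$ in $e$ variables. So multiplication by some $\varpi^c$ on $A^\circ$ factors through a finite free $A_0^\circ$-module. Applying inverse powers of Frobenius, multiplication by $\varpi^{c/p^m}$ on $(A^\circ)^{1/p^m}$ factors through a finite free $(A_0^\circ)^{1/p^m}$-module. Modulo $\varpi$, the local cohomology of the latter at a closed point lies in degree $e$. Now let $m\to\infty$.
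\end{proof}

\begin{lm}\label{lm:bump}
Let $\square\subset\R^M$ be a closed cube with rational vertices such that $\rho^{-1}(\square)$ lies in a good set. Let $\psi\le\psi'\le\psi+1$ be weights that agree outside a compact subset of the interior of $\square$. Then $H^i(\PP,\cF_\pi\otimes\cO(\psi)/\cO(\psi'))$ is almost zero for $i<d$.
\end{lm}

\begin{proof}
By a monomial we mean a constant multiple of a character of $\mathbb G_m^M$. Let $Y$ be the affinoid over $\square$. It is defined by inequalities $|h_l|\le1$, with one monomial $h_l$ for each facet. Let $Z\subset Y$ be the closed subset where all $|h_l|<1$. Our sheaf is supported in $Z$, so we may compute $H_Z^i(Y,\cdot)$. There is an exact sequence
\[
0\to\frac{\cO(\psi)}{\cO(\psi')}\to\frac{\cO(\psi'-1)}{\cO(\psi')}\to\frac{\cO(\psi-1)}{\cO(\psi)}\to\frac{\cO(\psi'-2)}{\cO(\psi'-1)}\to\cdots .
\]
So it suffices to show that $H^i_Z(Y,\cF_\pi\otimes\cO(\psi)/p)$ is almost zero for $i<d$, for every weight $\psi$.

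On $Y$ the sheaf $\cF_\pi$ is a filtered colimit of finite local systems, and we may replace it by one of them. After an affine change of coordinates, $Y$ is a rational subset of the unit torus. Let $Y_\infty\to Y$ be the fibre product of the toric tower with a finite Galois cover that trivializes the local system. Its tilt is the completed perfection of a smooth affinoid of dimension $d$. By the Hochschild--Serre spectral sequence, it suffices to treat $H^i_Z(Y_\infty,\cO(\psi)/p)$.

Write $p^r\psi\circ\rho=\max_j\val(g_j)$ with monomials $g_j$. Let $w$ be a new coordinate, with all its $p$-power roots, and put
\[
\widehat Y=\{(y,w):y\in Y_\infty,\ |w^{p^r}|\le|g_j(y)|\text{ for all }j\}.
\]
The tilt of $\widehat Y$ is the completed perfection of a smooth affinoid of dimension $d+1$. Let $\widehat Z\subset\widehat Y$ be the closed subset where all $|h_l|<1$ and all $|w^{p^r}/g_j|<1$. Cohomology of $\cO^+/p$ with support in $\widehat Z$ is almost the local cohomology of $\cO^+(\widehat Y)/p$ along the ideal generated by these functions.

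This ideal defines a finite set. Indeed, $\widehat Y$ is a limit of affinoids that are finite over the polyhedral domain in $\mathbb G_m^M\times\A^1$ given by the same inequalities. So the reduction of $\widehat Y$ is integral over the reduction of that domain. The latter is spanned by monomials of norm one. By Farkas' lemma, a power of each non-constant one is a non-empty product of the $h_l$ and the $w^{p^r}/g_j$, up to a unit constant. So the ideal has a zero-dimensional zero set in the noetherian space underlying the reduction of $\widehat Y$.

By Lemma \ref{lm:CM}, $H^i_{\widehat Z}(\widehat Y,\cO^+/p)$ is almost zero for $i\le d$. On the other hand, expanding in $w$ gives an almost isomorphism
\[
H^{i+1}_{\widehat Z}(\widehat Y,\cO^+/p)\cong\bigoplus_{\alpha\in\Z[1/p]_{>0}}H^i_Z(Y_\infty,\cO(\alpha\psi)/p)\,w^{-\alpha}.
\]
The summand $\alpha=1$ gives the result.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lef}}

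The set $\rho(\PP\setminus U)$ is bounded, say contained in $(-T,T)^M$ with $T\in\Z$. Put $\psi_0(x)=\max(0,|x_1|-T,\dots,|x_M|-T)$ and $\mathbf B=\{\psi_0\le1\}$. Let
\[
\mathcal J=\cO(\psi_0)/\cO(\max(\psi_0,1))\subseteq\cO^+/p,
\]
extended by zero to $\PP$. The quotient of $\cO^+/p$ by $\mathcal J$ is supported on a closed subset of $\PP$ that lies in $U$. So a class that dies on $U$ comes from $H^i(\PP,\cF_\pi\otimes\mathcal J)$. We must show that this group is almost zero for $i<d$.

Fix a small $\epsilon$. Choose $\eta>0$ such that $q(x)=\eta\sum x_j^2$ is at most $\epsilon$ on $\mathbf B$. Choose $0<\delta<\epsilon/2$ so small that every closed ball of radius $\sqrt{2\delta/\eta}$ meeting $\mathbf B$ lies in the interior of a cube as in Lemma \ref{lm:bump}.

We raise $\psi_0$ in small steps. Suppose that $\psi$ is a weight with
\[
\psi_0\le\psi\le\max(\psi_0,1),\qquad\psi\ge q+s\ \text{ on }\mathbf B,
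\]
for some $s\le1-2\epsilon$. Initially $\psi=\psi_0$ and $s=-\epsilon$. By approximating tangent planes, choose finitely many affine weights $\ell$ such that each $\ell\le q+s+2\delta$ on $\R^M$, and their maximum is at least $q+s+\delta$ on $\mathbf B$. Discard those with $\ell\le\psi_0$ on $\mathbf B$.

Each remaining $\ell$ is less than $1$ on $\mathbf B$. So the convex set $\{\ell>\psi_0\}$ meets $\mathbf B$ but not its boundary, and hence lies in $\mathbf B$. It follows that $\{\ell>\psi\}\subseteq\{\ell>q+s\}$, which is a ball of radius at most $\sqrt{2\delta/\eta}$. Thus Lemma \ref{lm:bump} applies to the pair $\psi\le\max(\psi,\ell)$. Adjoining the functions $\ell$ one at a time, we obtain a weight that satisfies the displayed conditions with $s+\delta$ in place of $s$.

After finitely many steps we reach a weight $\psi$ with $\psi\le\max(\psi_0,1)\le\psi+2\epsilon$. By construction, $H^i(\PP,\cF_\pi\otimes\cO(\psi_0)/\cO(\psi))$ is almost zero for $i<d$. The kernel of $\mathcal J\twoheadrightarrow\cO(\psi_0)/\cO(\psi)$ is killed by $p^{2\epsilon}$. Since $\epsilon$ was arbitrary, the theorem follows.\qed

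\end{document}
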